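# Semistrictification in every dimension and the homotopy theory of algebraic weak ω-categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every weak $n$-category in the sense of Batanin and Leinster, for $n\le\omega$, is equivalent to a quasistrict one. In a quasistrict $n$-category, composition and whiskering are strictly associative, unital and distributive, and only interchange is weak. We deduce this from a comparison theorem: the weak and the quasistrict algebraic definitions both present the standard homotopy theories of $(n,n)$-categories, of $(\infty,n)$-categories and of coinductively complete $(\infty,\infty)$-categories. We also construct the folk model structure on weak ω-categories.

## 1. Introduction

### 1.1 The problem and previous results

Bar and Vicary [BV] call a definition of $n$-category *quasistrict* if it is strictly associative and unital and models all homotopy $n$-types. Their signatures and diagrams are the computads and cells of free sesquicategories [Ar]. They add interchange data by hand for $n\le4$. They leave open a systematic definition in all dimensions, and the equivalence with weak $n$-categories.

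Behind this lies an older question. Do the algebraic globular definitions of higher category [Ba, Le] agree with the homotopical ones, such as Rezk's $\Theta_n$-spaces [Re2]?

The best results I know are the following.

- **Weak interchange.** Every tricategory is equivalent to a Gray-category [GPS]. Beyond dimension 3 there are candidate definitions [BV, BL, Do, Ri, Ar], without a corresponding equivalence theorem. Araújo [Ar] proposed adjoining coherences freely to the sesquicategory operad, and posed the semistrictification problem for the result.
- **Weak units.** Henry [He] for groupoids, and Chanavat and Hadzihasanovic [CH] for their diagrammatic $(\infty,n)$-categories, strictify the composition of round diagrams. Units remain weak.
- **Groupoids.** Cisinski [Ci1] recovered a homotopy type from its Batanin ω-groupoid. The homotopy hypothesis for Grothendieck's groupoids was proved in dimension 3 in [HL], and recently in all dimensions in [OAI].
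- **Non-invertible cells.** Partial comparisons with Segal-type models are in [Co]. Weak equivalences of weak ω-categories satisfy two-out-of-three [FHM]. The folk model structure is known for strict ω-categories [LMW].

### 1.2 Definitions

Let $S$ be the free strict ω-category monad on globular sets. A *globular operad* is a monad $P$ with a cartesian monad map $p:P\to S$. We always assume $(PG)_0=G_0$. Write $D_k$ for the $k$-globe and $\partial D_k$ for its boundary. A *cover*, or trivial fibration, is a map with the right lifting property against all $\partial D_k\to D_k$. The operad $P$ is *contractible* if every $PG\to SG$ is a cover.

Let $k\ge1$. A pasting scheme $\theta$ of dimension at most $k$ has a total composite, which is a $k$-cell of $S\theta$. A *$k$-dimensional coherence problem* is such a $\theta$ with a lift $b:\partial D_k\to P\theta$ of the boundary of this cell.

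We can *adjoin operations* solving a set of such problems, freely in the category of globular operads. An algebra for the new operad is a $P$-algebra $A$ with, for each problem, a function $\mathrm{Hom}(\theta,A)\to A_k$ whose boundary is prescribed by $b$. No equations are added, and nothing changes below dimension $k$.

We call $P$ *cellular over $P_0$* if it is the colimit of $P_0\to P_1\to\cdots$, where $P_k$ is obtained from $P_{k-1}$ by adjoining $k$-dimensional operations. There are two main examples.

- Start from the identity monad and solve every problem at every stage. The result is Leinster's operad $\mathrm{Lei}$, whose algebras are the **weak ω-categories** [Le].
- An *ω-sesquicategory* is, recursively, a category $C$ with a lift of $\mathrm{Hom}_C:C^{op}\times C\to\mathrm{Set}$ to ω-sesquicategories along the set-of-objects functor. It has identities, composition and whiskering, satisfying all the strict laws except interchange. Sesquicategories are the algebras of a globular operad $\mathrm{Sq}$ [Ar]. Its problems of dimension at most 2 already have solutions. Solving every problem in each dimension $k\ge3$ gives a contractible operad $\mathrm{Gr}$. We call its algebras **quasistrict ω-categories**.

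An algebra is *$n$-dimensional* if it has only identity cells above dimension $n$. This defines weak and quasistrict $n$-categories.

A contractible operad has identity and binary composition operations; fix a choice of them. Coinductively, a cell $x:u\to v$ is *invertible* if there are a cell $y:v\to u$ and invertible cells $x*y\to\mathrm{id}$ and $y*x\to\mathrm{id}$.

A map of algebras $f:A\to B$ is a *weak equivalence* if the following holds. For every $b:\partial D_k\to A$ and every $k$-cell $y$ with boundary $fb$, there are a $k$-cell $x$ with boundary $b$ and an invertible cell $fx\to y$. This is the usual definition [LMW, FHM]. Write $W$ for the class of weak equivalences.

Let $\mathrm{Cat}_\omega$ be the ∞-category of $(\infty,\infty)$-categories, that is, of complete Segal Θ-spaces [Re2, Lo]. Let $\mathcal C\subset\mathrm{Cat}_\omega$ consist of the *coinductively complete* ones, in which every coinductively invertible cell is an equivalence [ORW, GH]. It contains all $(\infty,n)$-categories.

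### 1.3 Results

**Theorem A (comparison).** *Let $P$ be contractible, and cellular over the identity monad or over $\mathrm{Sq}$. There is a functor $R:\mathrm{Alg}(P)\to\mathcal C$ which inverts exactly the weak equivalences and induces an equivalence of ∞-categories*
$$\mathrm{Alg}(P)[W^{-1}]\simeq\mathcal C .$$
*For each finite $n$ it also induces the following equivalences.*

| $P$-algebras, localized at $W$ | homotopical model |
|---|---|
| all cells above dimension $n$ invertible | $(\infty,n)$-categories |
| $n$-dimensional | $(n,n)$-categories |
| $n$-dimensional, all cells of positive dimension invertible | homotopy $n$-types |

**Theorem B (semistrictification).** *Let $Q$ be contractible and cellular over $\mathrm{Sq}$, for example $Q=\mathrm{Gr}$. Let $\varphi:\mathrm{Lei}\to Q$ be an operad map; one exists by contractibility.*

1. *For every weak ω-category $A$ there are a $Q$-algebra $B$ and a span of covers of weak ω-categories $A\leftarrow Z\to\varphi^*B$. If $A$ is $n$-dimensional, then $Z$ and $B$ can be chosen $n$-dimensional.*
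2. *The functor $\varphi^*$ induces an equivalence of localizations, both for ω-categories and for $n$-categories.*
3. *If $A$ is free on a computad, then the unit map from $A$ to the free $Q$-algebra on $A$ is a weak equivalence.*

By part 3, a cell constructed quasistrictly over a presentation, with boundary coming from the weak theory, exists in the weak theory up to an invertible cell.

**Theorem C (folk model structure).** *Let $P$ be contractible and cellular over the identity monad, for example $P=\mathrm{Lei}$. Then $\mathrm{Alg}(P)$ has a left proper combinatorial model structure with weak equivalences $W$ and generating cofibrations $P\partial D_k\to PD_k$. Every object is fibrant.*

The operad $\mathrm{Gr}$ has infinitely many generating interchangers. I do not claim that the particular finite list of families proposed in [BV] for $n=4$ is complete.

### 1.4 Method

We consider models of $P$ in spaces. Section 3 shows, for every contractible $P$, that the universal map from such a model to a Segal Θ-space is a cover. The proof removes the weakness of $P$ one dimension at a time, using Rezk completion. Descending from a coskeletal cutoff is also a feature of [OAI], which proceeds differently, by constructing path objects with the help of inverses.

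Section 4 shows that, for the operads of Theorem A, cell complexes formed in spaces are set-valued. This is where strict interchange has to be excluded. Section 5 combines the two results.

## 2. Preliminaries

We use ∞-categories as in [Lu]. Presheaves take values in spaces. *Discrete* means set-valued, and a map of spaces is *surjective* if it is surjective on $\pi_0$.

### 2.1 Models in spaces

Let $\mathcal G$ be the ∞-category of globular spaces. For a globular set $G$ and $X\in\mathcal G$, put $X\langle G\rangle=\mathrm{Map}(G,X)$. A map $X\to Y$ is a *cover* if
$$X\langle D_k\rangle\to X\langle\partial D_k\rangle\times_{Y\langle\partial D_k\rangle}Y\langle D_k\rangle$$
is surjective for all $k\ge0$. Covers are stable under pullback and under finite and countable composition. If $f$ and $gf$ are covers, then so is $g$, because boundaries lift along $f$ one cell at a time.

Let $\Theta_0$ be the category of pasting schemes and globular maps. Let $T_P$ have the same objects, with $T_P(\theta,\theta')=\mathrm{Hom}(\theta,P\theta')$. Thus $T_S$ is Joyal's category Θ.

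A presheaf $X$ on $T_P$ has an underlying globular space $UX$, and we often omit $U$. We call $X$ a *model* if the Segal maps $X(\theta)\to X\langle\theta\rangle$ are equivalences. The models form an accessible localization $\mathrm{Mod}(P)$ of $\mathrm{PSh}(T_P)$, closed under filtered colimits. Write $F$ for the left adjoint of $U:\mathrm{Mod}(P)\to\mathcal G$. By the nerve theorem [Be, We], the discrete models are exactly the $P$-algebras.

An operad map $q:P\to Q$ gives a restriction functor $q^*$. It commutes with $U$, and it preserves and reflects models. Write $q_!$ for its left adjoint on presheaves and $L_q$ for its left adjoint on models.

**Lemma 2.1.** *For a globular set $G$, the model $FG$ is the discrete algebra $PG$. In particular, $F\theta$ is the presheaf represented by $\theta$.*

*Proof.* Left Kan extend $\mathrm{Hom}(-,G)$ along $\Theta_0\to T_P$. Maps from the result to a model $X$ form the space $X\langle G\rangle$. The value of the Kan extension at $\theta$ is the classifying space of the category of pairs $(\theta\to P\theta',\ \theta'\to G)$. Among the pairs with a given composite $\theta\to PG$, the generic factorization [We] is initial. So this value is the set $\mathrm{Hom}(\theta,PG)$. ∎

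Define $\mathrm{Mod}_n(P)$ and its covers in the same way, using only pasting schemes of dimension at most $n$. It depends only on $P$ in dimensions at most $n$, and Lemma 2.1 holds for it with the same proof. Let $\mathrm{tr}_n:\mathrm{Mod}(P)\to\mathrm{Mod}_n(P)$ be restriction.

**Lemma 2.2.**

1. *The functor $\mathrm{tr}_n$ has a right adjoint $c_n$, given by the coskeleton on underlying globular spaces.*
2. *The functor $\mathrm{tr}_n$ commutes with $L_q$ and with the units of $L_q\dashv q^*$.*
3. *If $Z\to\mathrm{tr}_nX$ is a cover, then $X\times_{c_n\mathrm{tr}_nX}c_nZ\to X$ is a cover whose truncation is the given one.*

*Proof.* The truncation of $F\theta$ is free on the $n$-globular set $\theta_{\le n}$. Hence the right Kan extension of $Z\in\mathrm{Mod}_n(P)$ is $\theta\mapsto Z\langle\theta_{\le n}\rangle$. This is a model, which proves (1). The canonical map $q^*c_n\to c_nq^*$ is therefore an equivalence, and passing to left adjoints gives (2). The coskeleton of a cover is a cover, which gives (3). ∎

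A *relative cell complex* is a countable composite of pushouts, formed in $\mathrm{Mod}(P)$, of coproducts of the maps $F\partial D_k\to FD_k$. Every lifting problem from a relative cell complex to a cover has a solution. A *cell complex* is a model $X$ for which $\emptyset\to X$ is a relative cell complex.

**Lemma 2.3.** *Let $J$ be a small ordinary category. Every map in $\mathrm{Fun}(J,\mathrm{Mod}(P))$ factors as an objectwise relative cell complex followed by an objectwise cover. If the map is an equivalence on $0$-cells, both factors can be chosen with this property.*

*Proof.* At stage $k=0,1,\dots$, attach $J(j,-)\otimes(F\partial D_k\to FD_k)$ for each object $j$ and each component of the space of $k$-dimensional lifting problems at $j$. The functor $\mathrm{tr}_{k-1}$ preserves colimits, so this changes nothing below dimension $k$. Thus all problems of dimension $k$ are solved at stage $k$, and no new ones appear later. For the last assertion, omit stage $0$. ∎

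### 2.2 Rezk completion

Every pasting scheme has the form $[m](\theta_1,\dots,\theta_m)=\Sigma\theta_1\vee\dots\vee\Sigma\theta_m$, where Σ is suspension. For $K\in\mathrm{PSh}(\Theta)$, put $K_0=K(D_0)$. Call $K$ *outer Segal* if all the maps
$$K([m](\theta_1,\dots,\theta_m))\to K(\Sigma\theta_1)\times_{K_0}\dots\times_{K_0}K(\Sigma\theta_m)$$
are equivalences. Call $K$ *local* if, in addition, the Segal space $K|_\Delta$ is complete. Let $\ell$ be the reflection onto local objects. A *local equivalence* is a map inverted by $\ell$.

A map $K\to K'$ is *fully faithful* if
$$K(\theta)\simeq K'(\theta)\times_{(K'_0)^{\mathrm{ob}\,\theta}}K_0^{\mathrm{ob}\,\theta}\quad\text{for all }\theta.$$

Let $E_r$ be the nerve of the contractible groupoid on $r+1$ objects, and put $E=E_1$. We use two results of Rezk.

- The outer Segal presheaves and the local presheaves each form an exponential ideal, and $E\to1$ is a local equivalence. This is [Re2, §§6–7], applied to the wreath product $\Theta\cong\Delta\wr\Theta$.
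- For a Segal space $K$, the realization $|K^{E_\bullet}|$ is a complete Segal space [Re1, §14].

In particular, homotopy equivalences with respect to the interval $E$ are local equivalences.

**Lemma 2.4.** *If $K\in\mathrm{Mod}(S)$, then $\ell K\in\mathrm{Mod}(S)$, and $K\to\ell K$ is fully faithful and surjective on objects.*

*Proof.* We follow Rezk's argument. Each $K^{E_r}$ is outer Segal, and all simplicial operators in $K^{E_\bullet}$ are $E$-homotopy equivalences. So $K\to\hat K:=|K^{E_\bullet}|$ is a local equivalence. It is surjective on objects.

An outer Segal presheaf has a homotopy category enriched in the homotopy category of $\mathrm{PSh}(\Theta)$, and $E$-homotopies induce enriched natural isomorphisms. Hence the simplicial operators are fully faithful. Realization commutes with finite products, so descent shows that $K\to\hat K$ is fully faithful.

The Segal map of $\hat K$ at $\theta$ pulls back to that of $K$ along the surjection $K_0^{\mathrm{ob}\,\theta}\to\hat K_0^{\mathrm{ob}\,\theta}$. Thus $\hat K$ is a model.

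Finally, left Kan extension along $\Delta\to\Theta$ is restriction along the left adjoint $\Theta\to\Delta$. It therefore preserves products and nerves of categories. So $\hat K|_\Delta$ is Rezk's completion of $K|_\Delta$, and $\hat K$ is local. ∎

Call a presheaf on $\Theta^m$ *local* if it is local in each variable, and again write $\ell$ for the reflection. For $m=0$ there is no condition. Write $\boxtimes$ for the external product. The local equivalences are generated by external products of a generating local equivalence with representables. Any external product of local equivalences is a local equivalence.

Constant presheaves are local, so the colimit functor $K\mapsto|K|$ inverts local equivalences. External products of local objects are local. Locality is expressed by pullbacks, so it can be checked fibrewise over a constant presheaf. It follows that

$$\ell\text{ commutes with }\boxtimes\text{ and with colimits indexed by spaces.}\tag{1}$$

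## 3. The unit is a cover

**Theorem 3.1.** *Let $p:P\to S$ be any contractible globular operad. For every $X\in\mathrm{Mod}(P)$, the unit $X\to p^*L_pX$ is a cover.*

Define
$$P^{(k)}G=SG\times_{\mathrm{cosk}_kSG}\mathrm{cosk}_kPG .$$
This is a pullback of monads, and it is a contractible globular operad. It agrees with $P$ in dimensions at most $k$. A map $G'\to P^{(k)}G$ is a map $G'\to SG$ together with a lift to $PG$ on the cells of dimension at most $k$. These operads form a tower ending at $P^{(0)}=S$.

We first treat one step of the tower. **In §§3.1–3.2, fix $k\ge1$, assume $P=P^{(k)}$, and let $q:P\to Q=P^{(k-1)}$.** The map $PG\to QG$ is bijective below dimension $k$. It is surjective in dimension $k$, by contractibility. Above dimension $k$, it is bijective on the cells with any given boundary.

### 3.1 Restriction to $k$-fold homs

Let $B$ be a pasting scheme of dimension at most $k$, with $k$-cells $e_1,\dots,e_m$, where $m\ge0$. Let $B[\theta_1,\dots,\theta_m]$ be obtained by replacing $e_i$ with $\Sigma^k\theta_i$. It is the pushout of
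$$B_{<k}\leftarrow\coprod_i\partial D_k\to\coprod_i\Sigma^k\theta_i .\tag{2}$$
Every pasting scheme has this form.

Maps $\theta_i\to\theta_i'$ in Θ induce a map $B[\theta]\to S(B[\theta'])$ which sends cells of dimension at most $k$ to cells of $B[\theta']$. Since $P=P^{(k)}$, the unit of $P$ lifts this map canonically to $P(B[\theta'])$. We obtain functors
$$B[-]:\Theta^m\to T_P\to T_Q .$$
For a presheaf $X$ on $T_P$ or $T_Q$, let $X_B\in\mathrm{PSh}(\Theta^m)$ be its restriction along $B[-]$.

The presheaf $X_B$ maps naturally to the constant presheaf $X\langle B_{<k}\rangle$. For $b\in X\langle\partial D_k\rangle$, the *$k$-fold hom* $X(b)\in\mathrm{PSh}(\Theta)$ is the fibre of $X_{D_k}$ over $b$. There is a natural map
$$\sigma_B:X_B\longrightarrow\operatorname*{colim}_{w\in X\langle B_{<k}\rangle}X(w_1)\boxtimes\dots\boxtimes X(w_m),$$
where $w_i$ is the restriction of $w$ to the boundary of $e_i$. By (2),

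$$X\text{ is a model}\iff\text{every }\sigma_B\text{ is an equivalence and every }X(b)\in\mathrm{Mod}(S).\tag{3}$$

We use three definitions.

- A presheaf $X$ is *$k$-complete* if every $X_B$ is local. For a model, by (1) and (3), this says that every $X(b)$ is local.
- $\mathcal W$ is the class of maps $f$ such that every $f_B$ is a local equivalence. It is closed under colimits of arrows and pushouts, and satisfies two-out-of-three.
- A map of models is *$k$-cartesian* if it is an equivalence below dimension $k$ and fully faithful on all $k$-fold homs.

If $g$ and $gf$ are $k$-cartesian, then so is $f$. A $k$-cartesian map that is surjective on $k$-cells is a cover.

### 3.2 One step of the tower

**Lemma 3.2.** *For every $X\in\mathrm{PSh}(T_P)$, the unit $X\to q^*q_!X$ lies in $\mathcal W$.*

*Proof.* Both sides preserve colimits, so we may take $X$ representable. The unit is then the map of discrete models $P\theta\to q^*Q\theta$. It is bijective below dimension $k$.

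On each $k$-fold hom it is a fully faithful map of discrete presheaves that is surjective on objects. Such a map is an $E$-homotopy equivalence: a section on objects determines both the inverse and the homotopy. Now apply (3) and (1). ∎

**Lemma 3.3.** *On either $T_P$ or $T_Q$, the $k$-complete presheaves are reflective. The reflection $\ell_k$ satisfies $(\ell_kX)_B\simeq\ell(X_B)$, and it inverts exactly $\mathcal W$.*

*Proof.* Let $\lambda_B$ be left adjoint to $X\mapsto X_B$. The $k$-complete presheaves are the objects local for the maps $\lambda_{B'}(g)$, where $B'$ varies and $g$ is a generating local equivalence. So they are reflective.

It suffices to show that these maps lie in $\mathcal W$. Indeed, $X\to\ell_kX$ then lies in $\mathcal W$, which gives the formula. The last assertion follows because the functors $X\mapsto X_B$ are jointly conservative.

First consider $Q$. Let $B'$ have $k$-cells $e'_1,\dots,e'_r$. For $f\in T_Q(B,B')$, let $I_i(f)$ be the set of $j$ such that $e'_j$ occurs in the strict composite underlying $f(e_i)$. For fixed $f$, the sets $I_i(f)$ are pairwise disjoint. Moreover, naturally in $\theta$ and $\theta'$,
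$$T_Q(B[\theta],B'[\theta'])=\coprod_{f\in T_Q(B,B')}\ \prod_{i=1}^m\ \prod_{j\in I_i(f)}\Theta(\theta_i,\theta'_j).\tag{4}$$
For $Q=S$, these statements are the wreath product description $\Theta\cong\Theta_k\wr\Theta$ [Be]. In general, a morphism of $T_Q$ is a morphism of Θ with a lift on the cells of dimension less than $k$. Such lifts depend only on the underlying map $B\to B'$, so (4) follows.

For arbitrary $K_1,\dots,K_r\in\mathrm{PSh}(\Theta)$, we deduce
$$\big(\lambda_{B'}(K_1\boxtimes\dots\boxtimes K_r)\big)_B\simeq\coprod_f\ \Big(\prod_{j\notin\bigcup_iI_i(f)}|K_j|\Big)\times\mathop{\boxtimes}_{i=1}^m\ \prod_{j\in I_i(f)}K_j .$$
To see this, note that each $K_j$ occurs exactly once in each summand. So both sides preserve colimits in each variable, and they agree on representables by (4).

The right side preserves local equivalences in each variable, because products and external products preserve them and $|-|$ inverts them. This proves the claim for $Q$.

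For $P$, we have $q_!\lambda^P_{B'}=\lambda^Q_{B'}$. The claim follows from Lemma 3.2 and two-out-of-three. ∎

**Lemma 3.4.** *If $X$ is a model of $P$ or of $Q$, then so is $\ell_kX$, and $X\to\ell_kX$ is a $k$-cartesian cover.*

*Proof.* Apply Lemma 3.3. Taking $B$ of dimension less than $k$, so that $m=0$, shows that $X\to\ell_kX$ is an equivalence below dimension $k$. Taking $B=D_k$ and using (1) gives $(\ell_kX)(b)\simeq\ell(X(b))$.

By (1) again, the map $\sigma_B$ for $\ell_kX$ is obtained by applying $\ell$ to the map $\sigma_B$ for $X$. So it is an equivalence. The result now follows from (3) and Lemma 2.4. ∎

**Proposition 3.5.** *For $X\in\mathrm{Mod}(P)$, the unit $\eta:X\to q^*L_qX$ is a cover.*

*Proof.* Put $Y=\ell_kq_!X$. By Lemmas 3.2 and 3.3, the map $X\to q^*Y$ lies in $\mathcal W$. Its target is $k$-complete, so $q^*Y\simeq\ell_kX$. By Lemma 3.4, $Y$ is a model and $X\to q^*Y$ is $k$-cartesian.

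Both $Y$ and $\ell_kL_qX$ corepresent the functor $Y'\mapsto\mathrm{Map}(X,q^*Y')$ on $k$-complete $Q$-models. So they agree under $X$. In
$$X\xrightarrow{\ \eta\ }q^*L_qX\longrightarrow q^*\ell_kL_qX,$$
the composite and the second map are therefore $k$-cartesian. Hence $\eta$ is $k$-cartesian.

It remains to prove surjectivity on $k$-cells. Let $Z(\theta)\subset(L_qX)(\theta)$ be the union of the components consisting of diagrams whose $k$-cells all come from $X$. Since $\eta$ is an equivalence below dimension $k$, the restriction of such a diagram to $\theta_{\le k}$ lifts to $X$. Every $k$-cell of $Q\theta$ lifts to $P(\theta_{\le k})$, so its value on the diagram again comes from $X$.

Thus $Z$ is a subpresheaf of $L_qX$. It is a model, and $\eta$ factors through it. By the universal property of $L_qX$, the inclusion of $Z$ has a section. So $Z=L_qX$. ∎

### 3.3 Proof of Theorem 3.1

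For a model of $P^{(n)}$, apply Proposition 3.5 successively along $P^{(n)}\to\dots\to P^{(0)}=S$. The unit is a composite of covers.

Now let $X$ be any model of $P$. Since $\mathrm{Mod}_n(P)=\mathrm{Mod}_n(P^{(n)})$, we can form the $P^{(n)}$-model $X'=c_n\mathrm{tr}_nX$. By Lemma 2.2(2), the units of $X$ and $X'$ have the same $n$-truncation. So the unit of $X$ satisfies the cover condition through dimension $n$, for every $n$. ∎

## 4. Flatness

Let $n\le\infty$. A $P$-algebra $A$ is *$n$-flat* if, for every relative cell complex $A\to X$ in $\mathrm{Mod}(P)$, the model $X$ is discrete in dimensions at most $n$. *Flat* means ∞-flat. We call the operad $P$ *($n$-)flat* if its empty algebra is.

**Lemma 4.1.** *An algebra $A$ is $n$-flat if and only if every map of models $A\to X$ factors through a cover $Z\to X$ with $Z$ discrete in dimensions at most $n$.*

*Proof.* Necessity follows from Lemma 2.3. Conversely, if $A\to X$ is a relative cell complex, then lifting makes $X$ a retract of $Z$. ∎

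The next lemma lets us test flatness in a convenient presentation. It is an instance of the nerve construction for monads and theories; compare [BG].

**Lemma 4.2.** *Let $\mathcal M\subset\mathrm{Mod}(P)$ be a full subcategory containing all $F\theta$. Let $r:\mathcal M\to\mathcal D$ be a functor of ∞-categories over $\mathcal G$. Suppose that $rF\theta$ is free on $\theta$, meaning that*
$$\mathrm{Map}_{\mathcal D}(rF\theta,Y)\to Y\langle\theta\rangle$$
*is an equivalence for all $Y\in\mathcal D$. Then there is a functor $\nu:\mathcal D\to\mathrm{Mod}(P)$ over $\mathcal G$ with $\nu rX\simeq X$ naturally in $X\in\mathcal M$.*

*Proof.* Put $(\nu Y)(\theta)=\mathrm{Map}_{\mathcal D}(rF\theta,Y)$. By hypothesis this is a model with the same underlying globular space as $Y$. Applying $r$ to mapping spaces gives a natural map of models $X\to\nu rX$. It is the identity on underlying globular spaces, so it is an equivalence. ∎

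### 4.1 Sesquicategories

**Proposition 4.3.** *The operad $\mathrm{Sq}$ is flat.*

*Proof.* **A presentation.** Let $\mathcal M$ consist of the models that are discrete in dimensions at most 1. Let $\mathcal D$ be the ∞-category of pairs $(C,H)$, where $C$ is a small ordinary category and
$$H:C^{op}\times C\to\mathrm{Mod}(\mathrm{Sq})$$
is a functor whose $0$-cells are identified with $\mathrm{Hom}_C$. A morphism is a functor $f:C\to C'$ with a transformation $H\to f^*H'$ that agrees with $f$ on $0$-cells.

Formally, let $\mathcal E(\mathcal V)$ be the cartesian fibration over the 1-category of small categories with fibres $\mathrm{Fun}(C^{op}\times C,\mathcal V)$. Then $\mathcal D$ is the pullback of $\mathcal E(\mathrm{Mod}(\mathrm{Sq}))\to\mathcal E(\mathrm{Spaces})$ along $C\mapsto(C,\mathrm{Hom}_C)$. The underlying globular space of $(C,H)$ has the objects of $C$ as its $0$-cells and the $H(x,y)$ as its homs. The discrete objects of $\mathcal D$ are exactly the sesquicategories.

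**The functor $r$.** The free sesquicategory on the pasting scheme $[a]\vee\Sigma\theta\vee[b]$ contains the categories $[a]$ and $[b]$. Its hom from any object of $[a]$ to any object of $[b]$ is $\mathrm{Sq}\,\theta$, and whiskering acts on these homs by identities. This description gives a functor
$$\Delta\times\Delta\times T_{\mathrm{Sq}}\to T_{\mathrm{Sq}}.$$

Let $X\in\mathcal M$, and let $C$ be the category $\mathrm{tr}_1X$. Restricting $X$ along this functor gives a presheaf lying over $(a,b)\mapsto C_a\times C_b$. Taking fibres gives a functor
$$(\Delta/C)^{op}\times(\Delta/C)^{op}\to\mathrm{PSh}(T_{\mathrm{Sq}}).$$
By the Segal condition, its value at $(\alpha,\beta)$ sends $\theta$ to the fibre of $X(\Sigma\theta)$ over $(\alpha(a),\beta(0))$. This value is a model. The functor also inverts the morphisms that preserve the last vertex of $\alpha$ and the first vertex of $\beta$.

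The last-vertex functor $\Delta/C\to C$ is a localization at the maps preserving last vertices [Ci2, §7.3], and dually for first vertices. Localization commutes with finite products. So our functor factors uniquely through a functor $H_X$ on $C^{op}\times C$.

These localizations are natural in $C$, so $H_X$ is functorial in $X$. Setting $\theta=D_0$ identifies its $0$-cells with $\mathrm{Hom}_C$. Thus $rX=(C,H_X)$ defines a functor $\mathcal M\to\mathcal D$ over $\mathcal G$. On discrete objects it is the evident equivalence.

**Free objects.** Let $\theta=[m](\theta_1,\dots,\theta_m)$, and let $C$ be the free category on the graph $\theta_{\le1}$. Put $h_l=C(-,l-1)\times C(l,-)$. In diagrams of globular sets on $C^{op}\times C$, let Γ be the pushout of
$$\mathrm{Hom}_C\leftarrow\coprod_lh_l\times\mathrm{ob}\,\theta_l\to\coprod_lh_l\times\theta_l .$$
Here sets are regarded as $0$-dimensional globular sets. The right-hand map is a monomorphism, so Γ is also the pushout in globular spaces. By Lemma 2.1, $(C,F\Gamma)$ is a discrete object of $\mathcal D$.

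A map $(C,F\Gamma)\to(C',H')$ consists of a graph map $f:\theta_{\le1}\to C'$ and, for each $l$, an extension to $\theta_l$ of the induced map $\mathrm{ob}\,\theta_l\to H'(f(l-1),f(l))$. This is precisely a map from $\theta$ to the underlying globular space of $(C',H')$.

So $(C,F\Gamma)$ is free on $\theta$. Being discrete, it is the free sesquicategory $rF\theta$. Hence Lemma 4.2 applies.

**Induction.** Let $X$ be any model. Choose a graph $G$ with a map to $X$ that satisfies the cover condition in dimensions 0 and 1. Then $\mathrm{tr}_1FG\to\mathrm{tr}_1X$ is a cover. By Lemma 2.2(3), $X$ is covered by some $X'\in\mathcal M$. In particular, $\mathrm{Sq}$ is 1-flat.

Suppose that $\mathrm{Sq}$ is $n$-flat, and write $rX'=(C,H)$. Use Lemma 2.3 to factor $F\mathrm{Hom}_C\to H$ through an objectwise cover $H'\to H$, without changing $0$-cells. Each $H'(x,y)$ is a cell complex, so it is discrete through dimension $n$.

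Therefore $\nu(C,H')\to\nu rX'\simeq X'\to X$ is a cover whose source is discrete through dimension $n+1$. By Lemma 4.1, $\mathrm{Sq}$ is $(n+1)$-flat. ∎

### 4.2 Adjoining operations

**Lemma 4.4.** *For any globular operad $P$, a relative cell complex $A\to Z$ between discrete models is injective.*

*Proof.* Let $A\hookrightarrow\tilde A$ be the partial map classifier in the topos of globular sets. The partial map $P\tilde A\supset PA\to A$ is classified by a map $P\tilde A\to\tilde A$.

The monad $P$ preserves pullbacks, and its unit and multiplication are cartesian. So the composite $\tilde A\to P\tilde A\to\tilde A$ classifies the identity of $A$. Likewise, both composites $PP\tilde A\to\tilde A$ classify the partial map $PPA\to A$. Thus $\tilde A$ is an algebra containing $A$ as a subalgebra.

The globular set $\tilde A$ is injective, so $\tilde A\to1$ is a cover. The inclusion $A\to\tilde A$ therefore extends over $Z$. ∎

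**Proposition 4.5.** *Let $P$ be obtained from a flat operad $P'$ by adjoining operations. If a $P$-algebra is flat as a $P'$-algebra, then it is flat. In particular, $P$ is flat.*

*Proof.* Let $\omega$ range over the new operations, with coherence problems $b_\omega:\partial D_{k_\omega}\to P'\theta_\omega$. Let $\mathcal D$ be the ∞-category of $P'$-models $Y$ equipped with lifts
$$\omega_Y:Y\langle\theta_\omega\rangle\to Y\langle D_{k_\omega}\rangle$$
of the maps $b_\omega^*:Y\langle\theta_\omega\rangle\to Y\langle\partial D_{k_\omega}\rangle$. A morphism is a map $f$ of $P'$-models with homotopies $f\omega_Y\simeq\omega_{Y'}f$ over the boundaries. Restriction gives a functor $r:\mathrm{Mod}(P)\to\mathcal D$, which is an equivalence on discrete objects.

We construct the free object of $\mathcal D$ on $\theta$. Put $A^{-1}=\emptyset$ and $A^0=P'\theta$. For each $\omega$ and each $w:\theta_\omega\to A^j$ that does not factor through $A^{j-1}$, attach a cell $e_{\omega,w}$ to $A^j$ along $b_\omega^*w$. Call the result $A^{j+1}$.

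All the $A^j$ are discrete because $P'$ is flat. The transition maps are injective by Lemma 4.4. So their union $A^\infty$ is a discrete object of $\mathcal D$, with $\omega(w)=e_{\omega,w}$.

To extend a map $f:A^0\to Y$ to a morphism $A^\infty\to Y$ of $\mathcal D$, we proceed by induction on $j$. For each $(\omega,w)$ we must give a cell with prescribed boundary, and a path from it to $\omega_Y(fw)$ over that boundary. These data form a contractible space. Thus $A^\infty$ is free on $\theta$. Being discrete, it is $rF\theta$, and Lemma 4.2 applies.

Now let $A$ be a $P$-algebra that is flat over $P'$, and let $A\to X$ be a map of $P$-models. In $\mathrm{Mod}(P')$, factor it as a relative cell complex $A\to Z$ followed by a cover $g:Z\to X$. Then $Z$ is discrete and $A\to Z$ is injective.

For each $w:\theta_\omega\to Z$, choose a cell $\omega_Z(w)$ with the prescribed boundary, and a path $g\omega_Z(w)\simeq\omega_X(gw)$ over the boundary. If $w$ lands in $A$, use the given data. Otherwise use the fact that $g$ is a cover. The maps $w$ form a set, so there is no further compatibility to check.

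We have factored $rA\to rX$ through $Z$ in $\mathcal D$. Apply $\nu$ and then Lemma 4.1. ∎

**Theorem 4.6.** *An operad cellular over $\mathrm{Sq}$ is flat. If $P$ is cellular over the identity monad, then every $P$-algebra is flat.*

*Proof.* Every algebra for the identity monad is flat, since pushouts of sets along injections are pushouts of spaces. Write $P=\operatorname{colim}P_n$. Let $A$ be the empty algebra in the first case and any $P$-algebra in the second. By Propositions 4.3 and 4.5, $A$ is flat over every $P_n$.

Given $A\to X$ in $\mathrm{Mod}(P)$, factor it in $\mathrm{Mod}(P_n)$ through a cover $Z\to X$ with $Z$ discrete. Since $\mathrm{Mod}_n(P_n)=\mathrm{Mod}_n(P)$, we may apply Lemma 2.2(3) to $\mathrm{tr}_nZ$. This factors $A\to X$ in $\mathrm{Mod}(P)$ through a cover whose source is discrete through dimension $n$. So $A$ is $n$-flat for all finite $n$. ∎

## 5. Proofs of the main theorems

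We use the following theorem of Ozornova, Rovelli and Walde [ORW]; see also [GH]. Their ∞-surjections are our covers.

> The subcategory $\mathcal C\subset\mathrm{Cat}_\omega$ is reflective, and the reflection is the localization at the covers. It inverts exactly the maps that are covers up to coinductively invertible cells.

In particular, the units of this reflection are covers, and a cover between objects of $\mathcal C$ is an equivalence. Covers form an accessible class, so $\mathcal C$ is presentable.

### 5.1 The functor $R$

Let $P$ be contractible.

**Proposition 5.1.** *The functor $p^*:\mathcal C\to\mathrm{Mod}(P)$ has a left adjoint $R$ whose units are covers. For $Y\in\mathcal C$, a map $X\to p^*Y$ is a cover if and only if its adjoint $RX\to Y$ is an equivalence. In particular, $R$ inverts covers.*

*Proof.* Put $\ell_0=\ell$. For $k\ge1$, let $\ell_k$ be as in §3 with $P=Q=S$. Given a model of $S$, apply these functors in a sequence in which each occurs infinitely often, and take the colimit.

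Completeness is a finite limit condition, so the colimit is complete at every level. It is the reflection into $\mathrm{Cat}_\omega$. The map to it is a cover by Lemmas 2.4 and 3.4.

Let $R$ be the composite of $L_p$, this reflection, and the reflection onto $\mathcal C$. By Theorem 3.1, its unit is a composite of three covers.

If $X\to p^*Y$ is a cover, then $RX\to Y$ is a cover by cancellation, and hence an equivalence. The converse is clear. For the last assertion, apply this to the composite $X\to X'\to p^*RX'$, where $X\to X'$ is a cover. ∎

**Proposition 5.2.** *A cell of a $P$-algebra $A$ is invertible if and only if its image in $RA$ is an equivalence. A map of algebras $f$ is a weak equivalence if and only if $Rf$ is an equivalence.*

*Proof.* The unit $\eta:A\to p^*RA$ takes the chosen composites and identities to composites and identities. So it takes invertible cells to coinductively invertible cells, which are equivalences in $RA$.

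Conversely, suppose that $\eta x$ is an equivalence. Since $\eta$ is a cover, we can lift its inverse to a cell $y$ with the reversed boundary. We can then lift the two witnessing equivalences to cells $x*y\to\mathrm{id}$ and $y*x\to\mathrm{id}$. These cells again map to equivalences, so $x$ is invertible by coinduction.

Since $RA$ is complete, it follows that two parallel cells of $A$ are joined by an invertible cell exactly when their images are joined by a path over the boundary.

Let $f:A\to B$. Boundaries in $RA$ lift to $A$, and cells with lifted boundary lift along both units. So the definition of weak equivalence says exactly that $Rf$ is a cover. This holds if and only if $Rf$ is an equivalence. ∎

### 5.2 Proof of Theorem A

By Theorem 4.6, $P$ is flat. We use only that $P$ is flat and contractible.

Let $\mathcal C'\subset\mathcal C$ be a full subcategory closed under equivalence. Let $\mathcal A\subset\mathrm{Alg}(P)$ be its preimage under $R$. We claim that
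$$\mathcal A[W^{-1}]\simeq\mathcal C'.\tag{5}$$

Let $\mathrm{Fun}([m],\mathcal A)^W$ be the category of diagrams and objectwise weak equivalences. Mazel-Gee [MG, Theorem 3.8] proves that the localization is the complete Segal space associated with $[m]\mapsto|\mathrm{Fun}([m],\mathcal A)^W|$. So it suffices to show that each functor
$$\mathrm{Fun}([m],\mathcal A)^W\to\mathrm{Fun}([m],\mathcal C')^{\simeq}$$
has weakly contractible fibres.

By Proposition 5.1, the fibre $\mathcal K$ over $Y$ is the full subcategory of $\mathrm{Fun}([m],\mathrm{Mod}(P))_{/p^*Y}$ on the objectwise covers with discrete source. It has an object $A_0$, by Lemma 2.3 and flatness.

Let $I$ be a finite poset and $A:I\to\mathcal K$ a functor. Apply Lemma 2.3, with $J=I\times[m]$, to the map $\emptyset\to A\times_{p^*Y}A_0$. We obtain an objectwise cover $Z\to A\times_{p^*Y}A_0$, and $Z$ is discrete by flatness. Hence $Z$ is a functor $I\to\mathcal K$, with natural transformations
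$$A\leftarrow Z\to\mathrm{const}\,A_0 .$$
So $|I|\to|\mathcal K|$ is nullhomotopic. By subdivision, every map from a sphere to $|\mathcal K|$ is represented by a functor from a finite poset. Thus $\mathcal K$ is weakly contractible, which proves (5).

Taking $\mathcal C'=\mathcal C$ gives the main assertion. Taking the $(\infty,n)$-categories gives the first row of the table, by Proposition 5.2.

For the other two rows, recall that an $(n,n)$-category is an $(\infty,n)$-category whose $n$-fold homs are sets. Suppose that $A$ is $n$-dimensional. Then $RA$ is an $(\infty,n)$-category. Each of its $n$-fold homs is an ∞-groupoid covered by a globular set with only identities in positive dimensions, so its homotopy groups vanish. Hence $RA$ is an $(n,n)$-category.

Conversely, suppose that $RA$ is an $(n,n)$-category. Put
$$\tau A=p^*RA\times_{c_{n-1}\mathrm{tr}_{n-1}p^*RA}c_{n-1}\mathrm{tr}_{n-1}A,$$
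with $\tau A=p^*RA$ if $n=0$. This model agrees with $A$ below dimension $n$, and its $n$-fold homs are those of $RA$. So it is discrete and $n$-dimensional.

Both $A$ and $\tau A$ cover $p^*RA$, so the natural map $A\to\tau A$ is a weak equivalence. Thus, when $\mathcal C'$ consists of $(n,n)$-categories, the $n$-dimensional algebras in $\mathcal A$ have the same localization as $\mathcal A$. Apply (5) to the $(n,n)$-categories and to the $n$-types. ∎

### 5.3 Proof of Theorem B

Write $P=\mathrm{Lei}$, with structure maps $p:P\to S$ and $q:Q\to S$. For a $Q$-algebra $B$, the cover $B\to q^*R_QB$ restricts to a cover $\varphi^*B\to p^*R_QB$. By Proposition 5.1, $R_P\varphi^*\simeq R_Q$. Part 2 now follows from Theorem A.

For part 1, put $Y=R_PA$. Since $Q$ is flat, there is a cover $B\to q^*Y$ with $B$ discrete. Since $P$ is flat, there is a cover
$$Z\to A\times_{p^*Y}\varphi^*B$$
with $Z$ discrete. The two projections give the required span.

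If $A$ is $n$-dimensional, apply $\tau$ to this span. By its formula, $\tau$ preserves covers and commutes with $\varphi^*$. The map $A\to\tau A$ is surjective on $n$-cells because the unit is a cover. It is injective because parallel $n$-cells with the same image are joined by an $(n+1)$-cell. So $\tau A\cong A$.

For part 3, flatness of $P$ shows that the pushouts building $A$ from its computad are also pushouts in $\mathrm{Mod}(P)$. Thus $A$ is a cell complex, and so is $L_\varphi A$. By flatness of $Q$, the latter is discrete. It is therefore the free $Q$-algebra on $A$.

Since $R_QL_\varphi\simeq R_P$, both the composite and the second map in
$$A\to\varphi^*L_\varphi A\to p^*R_QL_\varphi A$$
are covers. So $R_P$ inverts the first map, which is therefore a weak equivalence. ∎

### 5.4 Proof of Theorem C

We use Smith's theorem in the form given in [Lu, §A.2.6]. On a locally presentable category, a class $W$ and a set $I$ of maps define a left proper combinatorial model structure if the following conditions hold.

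1. $W$ is accessible, contains the isomorphisms, satisfies two-out-of-three, and is closed under filtered colimits.
2. $W$ is stable under pushout along pushouts of maps in $I$.
3. Every map with the right lifting property against $I$ lies in $W$.

Take $I=\{P\partial D_k\to PD_k\}$. The functor $R:\mathrm{Alg}(P)\to\mathcal C$ preserves filtered colimits, and $W$ is the preimage of the equivalences. This gives condition 1.

By Theorem 4.6, every algebra is flat. So the pushouts in condition 2 are pushouts in $\mathrm{Mod}(P)$, and $R$ preserves them. This gives condition 2. Condition 3 holds because $R$ inverts covers.

Finally, let $A\to B$ be a trivial cofibration and let $A\to X$ be a map of algebras. Since $RA\simeq RB$, the composite $A\to p^*RX$ extends over $B$. By flatness, $A\to B$ is a retract of a relative cell complex in $\mathrm{Mod}(P)$. So the extension lifts, under $A$, along the cover $X\to p^*RX$. Hence $X$ is fibrant. ∎
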